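\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\LL}{\mathcal L}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\bn}{\mathbf n}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem{coralph}[theoalph]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Length gaps and arithmeticity in variable curvature}
\author{Claude}
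\date{Autonomous unpublished manuscript}

\begin{abstract}
Sarnak proposed to recognize arithmetic hyperbolic surfaces by the spacing of the numbers $2\cosh(\ell/2)$, where $\ell$ runs over the lengths of closed geodesics. We solve the gap form of this problem among all Riemannian metrics. For any smooth metric of hyperbolic area on a closed orientable surface of genus at least two, the differences of these numbers are dense in $\R$, unless the metric is hyperbolic and derived from a quaternion algebra. For closed manifolds of higher dimension and curvature at most $-1$, they are always dense. In both settings, bounded clustering forces the metric to be locally symmetric. We also show that for every Reeb flow on a closed $3$-manifold and every $\beta<\htop/2$, there are arbitrarily many distinct periods in windows of size $e^{-\beta T}$ at suitable times $T$. The constant $1/2$ is optimal.
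\end{abstract}

\maketitle
\tableofcontents

\section{Introduction, statement of the results}

The \emph{length spectrum} of a chaotic geodesic flow is very crowded: an interval of size one near $T$ contains the lengths of roughly $e^{hT}$ closed geodesics, where $h$ is the entropy. This count says nothing about the spacing of \emph{distinct} lengths, since many geodesics may have the same length. That is what happens on \emph{arithmetic} hyperbolic surfaces. There, the numbers $2\cosh(\ell/2)$ are traces of a Fuchsian group, and Luo--Sarnak \cite{LuS} showed that only boundedly many of them lie in any unit interval. If the group is derived from a quaternion algebra, they are even uniformly separated.

Sarnak \cite{Sa} conjectured the two converses for Fuchsian lattices: bounded clustering should imply arithmeticity, and a positive gap should imply that the group is derived from a quaternion algebra. Schmutz \cite{Sm} proposed a similar criterion in terms of the growth of the trace set. For non-uniform lattices, the bounded clustering conjecture was proved by Geninska--Leuzinger \cite{GL}; see also Hao \cite{Hao}. These arguments use parabolic elements. In a related direction, Reid \cite{Re} proved that the length spectrum of an arithmetic surface determines its commensurability class among hyperbolic surfaces.

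All these results assume that the curvature is constant. Lafont--McReynolds \cite{LM} raised the problem of recognizing arithmetic manifolds from their lengths among \emph{all} Riemannian manifolds, and proposed a criterion based on arithmetic progressions. It is natural to ask whether Sarnak's conditions do this. A variable curvature metric has infinitely many degrees of freedom and no algebraic structure, and little is known about the spacing of its lengths. For negatively curved surfaces, the exponential error term in the prime geodesic theorem (Dolgopyat \cite{Do}, Pollicott--Sharp \cite{PS}) gives distinct lengths at distance $e^{-\delta T}$, for a small $\delta>0$ depending on the metric. Dolgopyat--Jakobson \cite{DJ} found much smaller gaps for generic negatively curved metrics, while Schenck \cite{Sch} obtained exponential lower bounds for a dense set of metrics of finite smoothness. None of this decides what happens, for a given metric, at the scale $e^{-hT/2}$ of arithmetic surfaces.

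In this paper we show that this scale is a universal threshold for $3$-dimensional Reeb flows (Theorem \ref{thmA}). We then show that, among suitably normalized Riemannian metrics, Sarnak's gap condition holds exactly for the surfaces derived from quaternion algebras (Theorem \ref{thmB}). No curvature assumption is needed in dimension two.

\subsection{Preliminaries}

Manifolds are connected, and all objects are $C^\infty$. For a flow $\Phi$, we let
\[
\LL(\Phi):=\{T>0:\Phi^T(z)=z\text{ for some }z\}.
\]
This is a set: multiplicities are ignored, and multiples of periods are included.

\begin{defi}[Density and clustering at a scale]
Let $\beta>0$. We say that $\Phi$ satisfies
\begin{itemize}
\item[$(\mathrm D_\beta)$] if every real number is a limit of differences $e^{\beta T}-e^{\beta T'}$, with $T,T'\in\LL(\Phi)$ tending to infinity;
\item[$(\mathrm C_\beta)$] if for some $c>0$ there are arbitrarily large $T$ such that $[T-e^{-\beta T},T+e^{-\beta T}]$ contains at least $cT$ elements of $\LL(\Phi)$.
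\end{itemize}
\end{defi}

The geodesic flow of a closed Riemannian manifold $(M,g)$ is a Reeb flow on the unit tangent bundle. We write $\LL(g)$ for its set of periods, $K$ for the sectional curvature, and
\[
\Tr(g):=\{2\cosh(\ell/2):\ell\in\LL(g)\}.
\]

\begin{defi}[Sarnak's conditions]
The metric $g$ has a \emph{gap} if the distances between distinct elements of $\Tr(g)$ are bounded away from zero. It has \emph{bounded clustering} if $\sup_X\#(\Tr(g)\cap[X,X+1])<\infty$.
\end{defi}

If $M$ is an orientable surface and $K\equiv-1$, let $\Gamma\subset\mathrm{SL}_2(\R)$ be the full preimage of its Fuchsian group. Then $\Tr(g)=\{|\tr\gamma|:\gamma\in\Gamma\setminus\{\pm I\}\}$. We say that $g$ is \emph{derived from a quaternion algebra} if $\Gamma$ is. By Takeuchi \cite{Ta}, this means that the traces of $\Gamma$ are algebraic integers generating a number field $k$, and that they are bounded under each non-identity embedding of $k$; in that case they are sent into $[-2,2]$. A non-zero integer of $k$ has norm at least one in absolute value, so that
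\begin{equation}\label{discrete}
\text{$g$ is derived from a quaternion algebra}\ \Longrightarrow\ \Tr(g)-\Tr(g)\text{ is uniformly discrete}.
\end{equation}

\subsection{Small gaps between the periods of a Reeb flow}

Our dynamical result is as follows.

\begin{theoalph}[A universal scale for distinct periods]\label{thmA}
Let $\Phi$ be the Reeb flow of a contact form on a closed $3$-manifold. Then $(\mathrm D_\beta)$ and $(\mathrm C_\beta)$ hold for every $0<\beta<\htop(\Phi)/2$.
\end{theoalph}

The range of $\beta$ is optimal. By \eqref{discrete}, both properties fail at $\beta=1/2$ for a surface derived from a quaternion algebra, whose entropy is one.

\subsection{Sarnak's conditions in variable curvature}

Some normalization of the metric is necessary. Indeed, multiplying all lengths by a positive integer replaces $\Tr(g)$ with a subset of itself.

\begin{defi}[Normalized metrics]\label{norm}
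A closed Riemannian manifold $(M,g)$ is \emph{normalized} if one of the following holds:
\begin{enumerate}[(a)]
\item $M$ is an orientable surface of genus at least two, and the area of $g$ is at most that of a hyperbolic metric on $M$;
\item $M$ is an orientable surface, $K<0$, and $\htop(g)\geq1$;
\item $\dim M\geq3$ and $K\leq-1$.
\end{enumerate}
\end{defi}

In case (a), the metric may have positive curvature and conjugate points. Every metric on such a surface satisfies (a) after rescaling.

\begin{theoalph}[Gap rigidity]\label{thmB}
Let $(M,g)$ be normalized. Then exactly one of the following holds:
\begin{enumerate}
\item $M$ is a surface, $K\equiv-1$, and $g$ is derived from a quaternion algebra;
\item $\Tr(g)-\Tr(g)$ is dense in $\R$.
\end{enumerate}
In particular, $g$ has a gap if and only if \textup{(1)} holds.
\end{theoalph}

\begin{theoalph}[Clustering rigidity]\label{thmC}
Let $(M,g)$ be normalized, and assume that $g$ is not a locally symmetric metric of maximal curvature $-1$. Then there are $c,\delta>0$ and arbitrarily large $X$ such that
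\[
\#\big(\Tr(g)\cap[X-X^{-\delta},X+X^{-\delta}]\big)\geq c\log X.
\]
In particular, a normalized surface with bounded clustering has $K\equiv-1$.
\end{theoalph}

\begin{coralph}\label{corD}
Let $(M,g)$ be a normalized surface. If $\LL(g)\subset\LL(g_0)$ for some closed orientable arithmetic hyperbolic surface $(M_0,g_0)$, then $g$ is hyperbolic and arithmetic.
\end{coralph}

\begin{remark}
Theorem \ref{thmC} reduces the bounded clustering problem for arbitrary surfaces to the case of constant curvature. We do not treat that case here, nor Schmutz's growth condition. Constant curvature enters our proofs only to identify the exceptional metrics in Theorem \ref{thmB}.
\end{remark}

\begin{remark}
The proofs compare closed orbits which make two long passages near a hyperbolic closed orbit. Moving one turn from one passage to the other changes the period only by a small symplectic action. The relation between period defects and symplectic areas is used by Otal \cite{Ot} and, for orbits with two long passages, by Florio--Leguil \cite{FL}. It also underlies the orbit pairs of Sieber--Richter \cite{SR}, studied rigorously on hyperbolic surfaces by Huynh--Kunze \cite{HK}. For asymptotics of periods near a homoclinic orbit in dimension three, see \cite{HKS,BDKL,Go}. We need a version which holds in any dimension and is uniform in the number of passages; this is Proposition \ref{periods}.
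\end{remark}

\section{Periods of closed orbits near a homoclinic orbit}

In this section, $\Phi$ is the Reeb flow of a contact form $\alpha$ on a closed manifold of dimension $2d+1$. We fix a hyperbolic closed orbit $p$ and a period $\ell$ of $p$, not necessarily the least one. We denote by $\chi=\chi(p)$ the smallest positive Lyapunov exponent of $p$, and set $\rho:=e^{-\chi\ell}$.

\subsection{Adapted coordinates}

Let $F$ be the Poincar\'e map associated with $\ell$, on a small transversal to $p$. It preserves $d\alpha$, and its local stable and unstable manifolds are transverse Lagrangian submanifolds. We may therefore parametrize the transversal by a map $\iota$, defined near $0\in\R^d\times\R^d$, so that these manifolds are $\{y=0\}$ and $\{x=0\}$ respectively, and $\iota^*d\alpha=d(y\cdot dx)$. Then $\iota^*\alpha-y\cdot dx=d\psi$ for some function $\psi$ with $\psi(0)=0$. After replacing $\iota(z)$ with $\Phi^{-\psi(z)}\iota(z)$, we have
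\[
\iota^*\alpha=y\cdot dx .
\]
Since $\Phi$ is the Reeb flow, any family of orbit segments going from $\iota(x,y)$ to $\iota(x',y')$ in time $t$ satisfies
\begin{equation}\label{action}
dt=y'\cdot dx'-y\cdot dx .
\end{equation}

The differential of $F$ at $0$ is $(x,y)\mapsto(Dx,(D^T)^{-1}y)$, where $D$ has spectral radius $\rho$. Fix numbers $\rho<\varrho_0<\varrho<\rho^{2/3}$. After a linear change $(x,y)\mapsto(Sx,(S^T)^{-1}y)$, we may assume that $\|D\|<\varrho_0$.

Let $\Pi$ be the spectral projection of $D$ for the eigenvalues of modulus $\rho$. On the range of $\Pi$, write $D=\rho RU$, where $R$ is semisimple with eigenvalues of modulus one, $U$ is unipotent, and $RU=UR$. There are an integer $\nu\geq0$ and an operator $Z\neq0$ such that $n^{-\nu}U^n\to Z$. Thus, on the range of $\Pi$,
\begin{equation}\label{jordan}
D^n=u_n\big(R^nZ+o(1)\big),\qquad u_n:=n^\nu\rho^n .
\end{equation}
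We let $\K$ be the closure of $\{R^n:n\in\Z\}$. It is a compact abelian group. For each non-empty open subset of $\K$, the set of integers $n$ such that $R^n$ lies in it has bounded gaps.

\subsection{Passages near the closed orbit}

Following Shilnikov \cite{Sh}, we describe a passage by its initial stable coordinate and its final unstable coordinate.

\begin{lemma}\label{passage}
There is $r>0$ with the following property. Set $B:=\{|x|\leq r\}\times\{|y|\leq r\}$. For $n\geq1$ and $(x,\eta)\in B$, there is a unique $F$-orbit segment $(x_j,y_j)_{0\leq j\leq n}$ in $B$ with $x_0=x$ and $y_n=\eta$. It satisfies $|x_j|\leq\varrho^j r$ and $|y_j|\leq\varrho^{n-j}r$. There is a smooth function $S_n$ on $B$, vanishing on $\{x=0\}\cup\{\eta=0\}$, such that
\[
y_0=\partial_xS_n(x,\eta),\qquad x_n=\partial_\eta S_n(x,\eta),\qquad\|S_n\|_{C^2(B)}=O(\varrho^n),
\]
and the corresponding $\Phi$-orbit segment has duration
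\begin{equation}\label{duration}
t_n(x,\eta)=n\ell+x_n\cdot\eta-S_n(x,\eta).
\end{equation}
\end{lemma}

\begin{proof}
Near $0$, the relation $F(x,y)=(x',y')$ can be written as
\[
x'=P(x,y'),\qquad y=Q(x,y'),
\]
with $P(0,\cdot)=0$ and $Q(\cdot,0)=0$. For $r$ small, we have on $B$
\[
\|\partial_xP\|,\ \|\partial_{y'}Q\|\leq\varrho_0,\qquad\|\partial_{y'}P\|\leq C|x|,\qquad\|\partial_xQ\|\leq C|y'|,
\]
with $\varrho_0+Cr<1$. Hence the system $x_{j+1}=P(x_j,y_{j+1})$, $y_j=Q(x_j,y_{j+1})$, $0\leq j<n$, is a fixed point problem for a contraction in the supremum norm, uniformly in $n$. Its solution satisfies $|x_j|\leq\varrho_0^jr$ and $|y_j|\leq\varrho_0^{n-j}r$. It is smooth in $(x,\eta)$, with first derivatives bounded independently of $j$ and $n$. If $\delta$ denotes a unit directional derivative, then
\[
|\delta x_{j+1}|\leq\varrho_0|\delta x_j|+O(\varrho_0^j),
\]
so $|\delta x_n|=O(n\varrho_0^n)=O(\varrho^n)$. In the same way, $|\delta y_0|=O(\varrho^n)$.

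Define $S_n$ by \eqref{duration}. By \eqref{action}, $dS_n=y_0\cdot dx+x_n\cdot d\eta$. Also $S_n(0,0)=0$, while $x_n=0$ if $x=0$, and $y_0=0$ if $\eta=0$. The remaining assertions follow.
\end{proof}

\begin{lemma}\label{asymptotics}
There are continuous maps $X(x)=\Pi x+O(|x|^2)$ and $Y(\eta)=\Pi^T\eta+O(|\eta|^2)$, where $X$ takes values in the range of $\Pi$, such that, uniformly on $B$,
\[
S_n(x,\eta)=u_n\big(\langle R^nZX(x),Y(\eta)\rangle+o(1)\big)\qquad\text{as }n\to\infty .
\]
\end{lemma}

\begin{proof}
Let $P_0:=P(\cdot,0)$ and $Q_0:=Q(0,\cdot)$. Set $j:=\lfloor n/2\rfloor$ and $k:=n-j$. Durations add up, so \eqref{duration} gives
\[
S_n(x,\eta)=S_j(x,y_j)-x_j\cdot y_j+S_k(x_j,\eta).
\]
We have $S_j(x,0)=0$, $\partial_\eta S_j(x,0)=P_0^j(x)$ and $x_j=\partial_\eta S_j(x,y_j)$. By Taylor's formula and Lemma \ref{passage},
\[
S_j(x,y_j)-x_j\cdot y_j=O(\varrho^{j+2k}),\qquad x_j=P_0^j(x)+O(\varrho^{j+k}).
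\]
Similarly, $S_k(x_j,\eta)=x_j\cdot Q_0^k(\eta)+O(\varrho^{k+2j})$. As $\varrho^{3/2}<\rho$, we get
\begin{equation}\label{middle}
S_n(x,\eta)=P_0^j(x)\cdot Q_0^k(\eta)+o(\rho^n).
\end{equation}

Choose $\varrho_1\in(\varrho^2,\rho)$ larger than the moduli of the eigenvalues of $D$ on $\ker\Pi$. The vectors $e_i:=P_0^{i+1}(x)-DP_0^i(x)$ are $O(\varrho^{2i}|x|^2)$. Hence the series
\[
X(x):=\Pi x+\sum_{i\geq0}D^{-i-1}\Pi e_i
\]
converges uniformly. Moreover $\Pi P_0^j(x)=D^jX(x)+O(\varrho^{2j})$ and $(I-\Pi)P_0^j(x)=O(\varrho_1^j)$. Therefore $P_0^j(x)=D^jX(x)+O(\varrho_1^j)$. The same argument gives $Y$ such that $Q_0^k(\eta)=(D^T)^kY(\eta)+O(\varrho_1^k)$. Inserting these in \eqref{middle}, we find
\[
S_n(x,\eta)=\langle D^nX(x),Y(\eta)\rangle+O\big(n^\nu(\varrho_1\rho)^{n/2}\big)+o(\rho^n),
\]
and we conclude by \eqref{jordan}.
\end{proof}

\subsection{Closed orbits with a prescribed itinerary}

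\begin{defi}[Excursion]
An \emph{excursion} is a triple $(x_*,\eta_*,A)$, with $(x_*,\eta_*)$ in the interior of $B$, $x_*,\eta_*\neq0$ and $A\in\R$, such that $\Phi^A\iota(0,\eta_*)=\iota(x_*,0)$, and such that this homoclinic orbit is transverse. Its \emph{amplitude} is the continuous function
\[
\kappa\colon\K\to\R,\qquad\kappa(\theta):=\langle\theta ZX(x_*),Y(\eta_*)\rangle .
\]
The excursion is \emph{non-degenerate} if $\kappa\not\equiv0$. We also set
\[
b(\theta):=\kappa(\theta)-\rho\,\kappa(R\theta).
\]
\end{defi}

Since $\rho<1$, we have $b\not\equiv0$ as soon as $\kappa\not\equiv0$: consider a maximum of $|\kappa|$. If $d=1$, every transverse homoclinic orbit of $p$ gives a non-degenerate excursion. Indeed, we may take $x_*,\eta_*$ as small as we wish, and then $X(x_*)Y(\eta_*)\neq0$.

\begin{prop}\label{periods}
Fix an excursion. There is $m_0$ such that, for every $k\geq1$ and every $\bn=(n_1,\dots,n_k)$ with integer entries at least $m_0$, the set $\LL(\Phi)$ contains a number
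\[
L(\bn)=\sum_{q=1}^k(n_q\ell+A)+W(\bn)
\]
with the following properties. If all entries of the $k$-tuples $\bn,\bn'$ are at least $m\geq m_0$, then
\begin{align}
W(\bn)&=-\sum_{q}u_{n_q}\big(\kappa(R^{n_q})+o(1)\big),\label{W}\\
W(\bn')-W(\bn)&=\sum_{q\,:\,n_q\neq n_q'}\Big[u_{n_q}\big(\kappa(R^{n_q})+o(1)\big)-u_{n'_q}\big(\kappa(R^{n'_q})+o(1)\big)\Big].\label{dW}
\end{align}
Here each $o(1)$ tends to $0$ as $m\to\infty$, uniformly in $k,q,\bn,\bn'$.
\end{prop}

\begin{proof}
For $(\xi,\eta)$ near $(0,\eta_*)$, the orbit of $\iota(\xi,\eta)$ reaches a point $\iota(x,y)$ near $\iota(x_*,0)$ after a time $\sigma$ near $A$. Transversality means that $\partial y/\partial\eta$ is invertible, so these orbit segments are parametrized by $(\xi,y)$ near $(0,0)$. Set $G(\xi,y):=A+x\cdot y-\sigma$. By \eqref{action},
\[
x=\partial_yG(\xi,y),\qquad\eta=\partial_\xi G(\xi,y),\qquad G(0,0)=0 .
\]

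Put $S_\infty:=0$, and allow the entries of $\bn,\bn'$ to be infinite. For $t\in[0,1]$, let $S^t_q:=(1-t)S_{n_q}+tS_{n'_q}$. With indices modulo $k$, consider the function
\[
\mathcal W_t:=\sum_q\Big[x_q\cdot y_q+\xi_q\cdot\eta_q-S^t_q(x_q,\eta_q)-G(\xi_q,y_{q+1})\Big]
\]
of the variables $(x_q,y_q,\xi_q,\eta_q)_q$. Its critical points are given by
\begin{equation}\label{critical}
(y_q,\xi_q)=\nabla S_q^t(x_q,\eta_q),\qquad x_q=\partial_yG(\xi_{q-1},y_q),\qquad\eta_q=\partial_\xi G(\xi_q,y_{q+1}).
\end{equation}
Substitute the last two equations in the first one. We obtain a fixed point problem for $(y_q,\xi_q)_q$ in a small ball for the supremum norm, whose radius does not depend on $k$. By Lemma \ref{passage}, the map involved has size and Lipschitz constant $O(\varrho^m)$, uniformly in $k$. For $m$ large it thus has a unique fixed point, which is smooth in $t$ and satisfies
\begin{equation}\label{close}
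(x_q,\eta_q)=(x_*,\eta_*)+O(\varrho^m).
\end{equation}

Let $W(\bn)$ be the critical value at $t=0$. It does not depend on $\bn'$, and the critical value at $t=1$ is $W(\bn')$. If $\bn$ is finite, then \eqref{critical} at $t=0$ says that $k$ passages, with $n_1,\dots,n_k$ turns, alternate with $k$ segments near the excursion and close up. By \eqref{duration} and the definition of $G$, the total duration of this closed orbit is $L(\bn)$.

The derivative of the critical value with respect to $t$ is $\partial_t\mathcal W_t$, evaluated at the critical point. Hence
\[
W(\bn')-W(\bn)=\int_0^1\sum_q\big(S_{n_q}-S_{n'_q}\big)\big(x_q(t),\eta_q(t)\big)\,dt .
\]
The terms with $n_q=n_q'$ vanish. Lemma \ref{asymptotics}, \eqref{close} and the continuity of $X,Y$ give \eqref{dW}. Finally, if $\bn'=(\infty,\dots,\infty)$, then the critical point at $t=1$ has $y_q=\xi_q=0$, so $W(\bn')=0$. This gives \eqref{W}.
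\end{proof}

\subsection{Differences of periods below the critical exponent}

\begin{prop}\label{subcritical}
Assume that $p$ has a non-degenerate excursion. Then $(\mathrm C_\beta)$ and $(\mathrm D_\beta)$ hold for every $0<\beta<\chi/2$.
\end{prop}

\begin{proof}[Proof of $(\mathrm C_\beta)$]
Let $\kappa_{\max}:=\max|\kappa|>0$, and choose $\varepsilon\in(0,1)$ with $(1-\varepsilon)\chi>2\beta$. The set of integers $i$ with $|\kappa(R^i)|>\kappa_{\max}/2$ has bounded gaps. Fix $r_0$ such that $\rho^{r_0/2}<1/8$. For some $c>0$ and all large $N$, we can pick at least $cN$ such integers in $[(1-\varepsilon)N,(1-\varepsilon/2)N]$, at mutual distance at least $r_0$. For each of them, $u_{2N-i}=o(u_i)$ as $N\to\infty$, so \eqref{W} gives
\[
\tfrac14\kappa_{\max}u_i\leq|W(i,2N-i)|\leq2\kappa_{\max}u_i .
\]
For large $i$ we have $u_{i+1}\leq\rho^{1/2}u_i$. By the choice of $r_0$, the numbers $W(i,2N-i)$ are therefore pairwise distinct. They are all $O(N^\nu e^{-(1-\varepsilon)\chi\ell N})$. Hence, for $N$ large, the periods $L(i,2N-i)$ are distinct and lie within $e^{-\beta T}$ of $T:=2N\ell+2A$.
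\end{proof}

\begin{proof}[Proof of $(\mathrm D_\beta)$]
By symmetry, it is enough to approximate a given number $s>0$ by $|e^{\beta T}-e^{\beta T'}|$. Choose $i_0$ such that $b_0:=b(R^{i_0})\neq0$, and define $\varphi\in\R$ by
\begin{equation}\label{phi}
\beta\,|b_0|\,e^{\beta\varphi-i_0\chi\ell}=s .
\end{equation}
Fix a small $\varepsilon>0$. Below, the constants in $O(\varepsilon)$ depend only on the excursion and on $\beta,i_0,s$. We use the itineraries
\[
\bn:=(i,j,m,\dots,m),\qquad\bn':=(i+1,j-1,m,\dots,m),
\]
where $m$ is repeated $k$ times. We first choose $m$ and $k$, and then take $i,j$ much larger.

\smallskip\noindent\emph{Step 1: adjusting the period modulo $\ell$.} By \eqref{W},
\[
L(\bn)=(i+j+km)\ell+(k+2)A-ku_m\big(\kappa(R^m)+o(1)\big)+O(u_i+u_j),
\]
where $o(1)$ refers to $m\to\infty$. Let $m\to\infty$ along a sequence on which $\kappa(R^m)$ tends to some $\kappa_0\neq0$.

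If $A/\ell$ is irrational, fix $k$ such that $(k+2)A$ is within $\varepsilon$ of $\varphi+\ell\Z$; then $ku_m\to0$. If $A/\ell$ is rational, take an integer $l\geq1$ with $lA\in\ell\Z$, and a real number $z$ with $z/\kappa_0>0$ and $2A-z\in\varphi+\ell\Z$. Set $k:=l\lfloor z/(l\kappa_0u_m)\rfloor$. Then $kA\in\ell\Z$ and $ku_m(\kappa(R^m)+o(1))\to z$.

In both cases, we can fix $m$, $k$ and an integer $N_0$ such that the terms $o(1)$ in Proposition \ref{periods} are smaller than $\varepsilon$, and such that for all large $i,j$,
\begin{equation}\label{step1}
L(\bn)=(i+j+N_0)\ell+\varphi+O(\varepsilon).
\end{equation}

\smallskip\noindent\emph{Step 2: choice of $i$ and $j$.} Consider the integers $i$ such that $|b(R^i)-b_0|<\varepsilon$ and $(i-i_0)\chi/\beta$ is within $\varepsilon$ of an integer. They form a set with bounded gaps, being the return times of a rotation of a compact group to a neighborhood of one of its orbit points. Since $\log i$ varies slowly and tends to infinity, this set contains arbitrarily large $i$ for which $\nu\log i/(\beta\ell)$ is within $\varepsilon$ of an integer as well. For such $i$, define $j$ by requiring $i+j+N_0$ to be the integer nearest to
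\[
(i-i_0)\frac\chi\beta-\frac{\nu\log i}{\beta\ell}.
\]
By \eqref{step1},
\begin{equation}\label{step2}
e^{\beta L(\bn)}u_i=e^{\beta\varphi-i_0\chi\ell}\big(1+O(\varepsilon)\big).
\end{equation}
Moreover, $j/i\to\chi/\beta-1>1$ as $i\to\infty$, so $u_j=o(u_i)$.

\smallskip\noindent\emph{Step 3: conclusion.} The itineraries $\bn,\bn'$ have the same sum and differ only in their first two entries. As $u_{i+1}/u_i\to\rho$, \eqref{dW} gives, for $i$ large,
\[
L(\bn')-L(\bn)=u_i\big(b_0+O(\varepsilon)\big).
\]
Together with \eqref{step2} and \eqref{phi}, this shows that $|e^{\beta L(\bn')}-e^{\beta L(\bn)}|=s(1+O(\varepsilon))$, where both periods are as large as we wish.
\end{proof}

\subsection{Differences of periods at the critical exponent}

When $\beta=\chi/2$, a rotation of the stable directions can replace the strict inequality. We only need the case $\chi=1$.

\begin{prop}\label{rotation}
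Assume that $\chi=1$, $\nu=0$, that $\K$ is connected, and that for some excursion the function $b$ takes both signs. Then $(\mathrm D_{1/2})$ holds.
\end{prop}

\begin{proof}
Fix $l\geq1$ and $\theta\in\K$. Let $\bn:=(i,i+2l)$ and $\bn':=(i+1,i+2l-1)$, with $i\to\infty$ and $R^i\to\theta$. By Proposition \ref{periods}, $L(\bn)=2(i+l)\ell+2A+o(1)$, and
\[
L(\bn')-L(\bn)=\rho^i\big(b(\theta)-\rho^{2l-1}b(R^{2l-1}\theta)+o(1)\big).
\]
Since $\rho=e^{-\ell}$, it follows that
\[
e^{L(\bn')/2}-e^{L(\bn)/2}\longrightarrow\tfrac12e^A\rho^{-l}\big(b(\theta)-\rho^{2l-1}b(R^{2l-1}\theta)\big).
\]
The right-hand side is a continuous function of $\theta$ on the connected set $\K$. As $l\to\infty$, its maximum tends to $+\infty$ and its minimum to $-\infty$. Thus every real number is such a limit.
\end{proof}

\subsection{Horseshoes: end of the proof of Theorem \ref{thmA}}

\begin{lemma}\label{horseshoe}
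Let $d=1$ and $0<c<\htop(\Phi)$. Then there is a hyperbolic closed orbit $p$ with $\chi(p)>c$ which has a non-degenerate excursion.
\end{lemma}

\begin{proof}
We use Katok's horseshoe theorem \cite{K80}, in its version for non-singular flows in dimension three \cite{LY,LS}: there is a transitive, locally maximal hyperbolic set $\Lambda$ of topological entropy larger than $c$. By Ruelle's inequality, the measure of maximal entropy of $\Lambda$ has positive Lyapunov exponent larger than $c$. On $\Lambda$, this exponent is the integral of a continuous function, and the measures carried by closed orbits are dense among invariant measures \cite{Si}. So some closed orbit $p\subset\Lambda$ has $\chi(p)>c$. As $\Lambda$ is a basic set which is not a single orbit, $p$ has a transverse homoclinic orbit.
\end{proof}

Theorem \ref{thmA} follows from Lemma \ref{horseshoe}, with $c=2\beta$, and Proposition \ref{subcritical}.

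\section{Length gaps of Riemannian metrics}

We now apply the previous section to geodesic flows. Since $2\cosh(T/2)=e^{T/2}+o(1)$, property $(\mathrm D_{1/2})$ implies that $\Tr(g)-\Tr(g)$ is dense in $\R$.

\subsection{Closed geodesics with exponent larger than one}

\begin{lemma}\label{excursions}
Let $(M,g)$ be closed with $K<0$, and let $p$ be a closed geodesic. Then the pairs $(x_*,\eta_*)$ of its excursions are dense in $B$. In particular, $p$ has a non-degenerate excursion.
\end{lemma}

\begin{proof}
Lift $p$ and its transversal to the universal cover, and let $p^-,p^+$ be the endpoints of the lift. The vectors $\iota(x,0)$ have forward endpoint $p^+$, and their backward endpoints parametrize a neighborhood of $p^-$. The vectors $\iota(0,\eta)$ have backward endpoint $p^-$, and their forward endpoints parametrize a neighborhood of $p^+$.

Given $(x,\eta)$ in the interior of $B$, with $x,\eta\neq0$, let $\zeta^-$ be the backward endpoint of $\iota(x,0)$ and $\zeta^+$ the forward endpoint of $\iota(0,\eta)$. Closed geodesics are dense, so some deck transformation $\gamma$ has its repelling and attracting fixed points arbitrarily close to $\zeta^-$ and $\zeta^+$. For $l$ large, $\gamma^lp^+$ is close to $\zeta^+$ and $\gamma^{-l}p^-$ is close to $\zeta^-$. Thus the geodesic from $p^-$ to $\gamma^lp^+$ contains a vector $\iota(0,\eta_*)$ with $\eta_*$ close to $\eta$, and its image under $\gamma^{-l}$ contains a vector $\iota(x_*,0)$ with $x_*$ close to $x$. This homoclinic orbit is transverse because the flow is Anosov.

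For the last assertion, choose $v$ in the range of $\Pi$ and $w$ in the range of $\Pi^T$ with $\langle Zv,w\rangle\neq0$. Take $(x_*,\eta_*)$ very close to $(\varepsilon v,\varepsilon w)$, with $\varepsilon$ small. Then $\kappa(I)\neq0$ by Lemma \ref{asymptotics}.
\end{proof}

\begin{prop}\label{alternative}
Let $(M,g)$ be normalized. Then either $g$ is locally symmetric with maximal curvature $-1$, or some hyperbolic closed geodesic $p$ satisfies $\chi(p)>1$ and has a non-degenerate excursion.
\end{prop}

\begin{proof}
We go through the cases of Definition \ref{norm}.

(a) Katok \cite{K82} proved that any metric on a closed surface of Euler characteristic $e(M)<0$ satisfies $\htop(g)^2\geq2\pi|e(M)|/\mathrm{Area}(g)$, with equality only in constant curvature. So either $K\equiv-1$, or $\htop(g)>1$ and Lemma \ref{horseshoe} applies.

(b) By Lemma \ref{horseshoe}, we may assume that $\htop(g)=1$. If the curvature is constant, then $K\equiv-1$. Otherwise, the measure of maximal entropy is not the Liouville measure \cite{K82}. The Liouville measure is the only invariant probability measure whose entropy equals its positive exponent \cite{BR}. Hence the exponent of the measure of maximal entropy exceeds $1$. By \cite{Si}, so does the exponent of some closed geodesic, and we apply Lemma \ref{excursions}.

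(c) Let $\mathcal U$ be the shape operator of the unstable horospheres, so that unstable Jacobi fields satisfy $J'=\mathcal UJ$. As $K\leq-1$, we have $\mathcal U\geq I$, and $\chi(p)\geq1$ for every closed geodesic. By Lemma \ref{excursions}, we may assume that $\chi(p)=1$ for all $p$.

Along a closed geodesic of length $\ell$, there is then a non-zero complex unstable Jacobi field $J$ with $|J(t+\ell)|=e^\ell|J(t)|$. Since $(\log|J|)'=\langle\mathcal UJ,J\rangle/|J|^2\geq1$, equality holds everywhere, and $J'=\mathcal UJ=J$. The real or the imaginary part of $e^{-t}J$ is thus a non-zero parallel normal field which spans, with the velocity, planes of curvature $-1$. By density of closed geodesics and compactness, such a field exists along every geodesic. Hamenst\"adt's hyperbolic rank theorem \cite{Ham} states that a closed manifold with $K\leq-1$ and this property is locally symmetric. Its maximal curvature is $-1$.
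\end{proof}

\subsection{Locally symmetric metrics in dimension at least three}

\begin{prop}\label{symmetric}
Let $(M,g)$ be closed and locally symmetric, with $\dim M\geq3$ and maximal curvature $-1$. Then $(\mathrm D_{1/2})$ holds.
\end{prop}

\begin{proof}
Every closed geodesic has $\chi=1$ and $\nu=0$. The range of $\Pi$ corresponds to the normal directions of curvature $-1$, that is, to the restricted root space of the indivisible root. It has dimension at least two, and $R$ acts on it by parallel transport.

A finite index subgroup of $\pi_1(M)$ is Zariski dense in the adjoint simple group of the universal cover. By Prasad--Rapinchuk \cite[Theorem 2]{PR}, it contains a regular loxodromic element $\gamma$ which generates a Zariski dense subgroup of a maximal torus. Let $p$ be the corresponding closed geodesic. The complexification of the range of $\Pi$ contains the root spaces of two distinct roots of this torus. Their ratio at $\gamma$ is a ratio of eigenvalues of $R$, and by Zariski density it is not a root of unity. So $R$ has infinite order. After replacing $\ell$ with a multiple, $\K$ is connected and non-trivial.

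Choose a vector $v\neq0$ in the range of $\Pi$ whose average over $\K$ is zero, and $w$ in the range of $\Pi^T$ with $\langle v,w\rangle\neq0$. The function $\kappa_1(\theta):=\langle\theta v,w\rangle$ is non-zero and has zero mean. The same is then true of $\kappa_1(\theta)-\rho\kappa_1(R\theta)$, which therefore takes both signs. By Lemma \ref{excursions}, there are excursions with $(x_*,\eta_*)$ arbitrarily close to $(\varepsilon v,\varepsilon w)$. For $\varepsilon$ small, $\varepsilon^{-2}\kappa$ is then uniformly close to $\kappa_1$, so $b$ takes both signs. We conclude by Proposition \ref{rotation}.
\end{proof}

\subsection{Hyperbolic surfaces}

It remains to identify the exceptional metrics among hyperbolic ones. Here Ratner's theorem plays the role that it has in the Oppenheim problem.

\begin{prop}\label{hyperbolic}
Let $(M,g)$ be a closed orientable surface with $K\equiv-1$. If $\Tr(g)-\Tr(g)$ is not dense in $\R$, then $g$ is derived from a quaternion algebra.
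\end{prop}

\begin{proof}
Let $H:=\mathrm{SL}_2(\R)$, and recall that $-I\in\Gamma$. Ratner's orbit closure theorem \cite{Ra}, applied to the diagonal subgroup of $H\times H$, shows that if two lattices $\Gamma_1,\Gamma_2\subset H$ are not commensurable, then $\Gamma_1\Gamma_2$ is dense in $H$.

Let $u\in\Gamma\setminus\{\pm I\}$ and $w:=I+u$. As $u$ is hyperbolic, $w$ is invertible. We claim that $w$ commensurates $\Gamma$. Otherwise $\Gamma w\Gamma=w(w^{-1}\Gamma w)\Gamma$ is dense in $wH$, on which the trace takes every real value. Since $\tr(\gamma_1w\gamma_2)=\tr(w\gamma_2\gamma_1)$, the numbers
\[
\tr(wv)=\tr v+\tr(uv),\qquad v\in\Gamma,
\]
are dense in $\R$. Any bounded open interval contains infinitely many of them, while $\Gamma$ has only finitely many traces in a bounded set. We may thus take $|\tr v|$ large. Then $\tr v$ and $\tr(uv)$ have opposite signs, and $\tr(wv)=\pm(|\tr v|-|\tr(uv)|)$. So $\Tr(g)-\Tr(g)$ is dense, a contradiction.

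The claim applies to $-u$ as well. In a basis of eigenvectors of $u$, the matrix $(I+u)(I-u)^{-1}$ is a multiple of $\mathrm{diag}(1,-1)$. Hence the commensurator of $\Gamma$ in the isometry group of the hyperbolic plane contains the reflection in the axis of $u$. Infinitely many axes meet a fixed compact set, so the commensurator is not discrete. By Margulis' commensurator criterion \cite[Chapter IX]{Ma}, $\Gamma$ is arithmetic.

Let $k$ be its invariant trace field and $\mathcal A\subset M_2(\R)$ its invariant quaternion algebra, which is spanned over $k$ by the group generated by the squares. Every element of the commensurator is a real multiple of an element of $\mathcal A$ \cite[Theorem 8.4.4]{MR}. As $w$ commutes with the non-central element $u^2\in\mathcal A$, it is a real multiple of an element of $kI+ku^2$. With $t:=\tr u$, the Cayley--Hamilton identity gives
\[
t\,w=(t+1)I+u^2 .
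\]
Therefore $t\in k$. Moreover, since $\Gamma$ is arithmetic, $t^2-2=\tr u^2$ is an algebraic integer, and its images under the non-identity embeddings of $k$ lie in $[-2,2]$. The same then holds for $t$. By Takeuchi's criterion, $\Gamma$ is derived from a quaternion algebra.
\end{proof}

\subsection{Proof of Theorems \ref{thmB} and \ref{thmC}, and of Corollary \ref{corD}}

Assume first that $g$ is not locally symmetric with maximal curvature $-1$. Let $p$ be given by Proposition \ref{alternative}. By Proposition \ref{subcritical}, $(\mathrm D_{1/2})$ holds, and so does $(\mathrm C_\beta)$ for some $\beta\in(1/2,\chi(p)/2)$. With $X:=2\cosh(T/2)$, the map $\ell\mapsto2\cosh(\ell/2)$ sends $[T-e^{-\beta T},T+e^{-\beta T}]$ injectively to an interval around $X$ of size $O(X^{1-2\beta})$. This proves Theorem \ref{thmC}, for any $0<\delta<2\beta-1$, and gives alternative (2) of Theorem \ref{thmB}.

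Assume now that $g$ is locally symmetric with maximal curvature $-1$. If $\dim M\geq3$, then (2) holds by Proposition \ref{symmetric}. If $\dim M=2$, then (1) or (2) holds by Proposition \ref{hyperbolic}. By \eqref{discrete}, alternative (1) excludes (2) and implies a gap, whereas (2) rules out a gap. This proves Theorem \ref{thmB}.

Finally, let $g$ and $g_0$ be as in Corollary \ref{corD}. The metric $g_0$ has bounded clustering \cite{LuS}, hence so does $g$. By Theorem \ref{thmC}, $K\equiv-1$. By \cite[Theorem 1]{Ta}, a Fuchsian lattice is arithmetic if and only if its traces are integers in a number field, and are bounded under every embedding which does not fix all their squares. This condition passes from $\Tr(g_0)$ to its subset $\Tr(g)$, so $g$ is arithmetic. \qed

\begin{thebibliography}{99}

\bibitem{BDKL} P. B\'alint, J. De Simoi, V. Kaloshin and M. Leguil, \emph{Marked length spectrum, homoclinic orbits and the geometry of open dispersing billiards}, Comm. Math. Phys. 374 (2020).

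\bibitem{BR} R. Bowen and D. Ruelle, \emph{The ergodic theory of Axiom A flows}, Invent. Math. 29 (1975).

\bibitem{Do} D. Dolgopyat, \emph{On decay of correlations in Anosov flows}, Ann. of Math. 147 (1998).

\bibitem{DJ} D. Dolgopyat and D. Jakobson, \emph{On small gaps in the length spectrum}, arXiv:1602.04532.

\bibitem{FL} A. Florio and M. Leguil, \emph{Smooth conjugacy classes of 3D Axiom A flows}, arXiv:2010.04120.

\bibitem{GL} S. Geninska and E. Leuzinger, \emph{A geometric characterization of arithmetic Fuchsian groups}, Duke Math. J. 142 (2008).

\bibitem{Go} A. Gogolev, \emph{Higher-order asymptotic formulae for periodic orbits of 3-dimensional volume-preserving Anosov flows and the Foulon conjecture}, arXiv:2610.31823.

\bibitem{Ham} U. Hamenst\"adt, \emph{A geometric characterization of negatively curved locally symmetric spaces}, J. Differential Geom. 34 (1991).

\bibitem{Hao} Y. Hao, \emph{Trace set of hyperbolic surfaces and conjecture of Sarnak and Schmutz}, preprint, 2024.

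\bibitem{HKS} G. Huang, V. Kaloshin and A. Sorrentino, \emph{On the marked length spectrum of generic strictly convex billiard tables}, Duke Math. J. 167 (2018).

\bibitem{HK} H. M. Huynh and M. Kunze, \emph{Partner orbits and action differences on compact factors of the hyperbolic plane. I: Sieber--Richter pairs}, Nonlinearity 28 (2015).

\bibitem{K80} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980).

\bibitem{K82} A. Katok, \emph{Entropy and closed geodesics}, Ergodic Theory Dynam. Systems 2 (1982).

\bibitem{LM} J.-F. Lafont and D. B. McReynolds, \emph{Primitive geodesic lengths and (almost) arithmetic progressions}, arXiv:1401.7487.

\bibitem{LY} Z. Lian and L.-S. Young, \emph{Lyapunov exponents, periodic orbits, and horseshoes for semiflows on Hilbert spaces}, J. Amer. Math. Soc. 25 (2012).

\bibitem{LS} Y. Lima and O. Sarig, \emph{Symbolic dynamics for three-dimensional flows with positive topological entropy}, J. Eur. Math. Soc. 21 (2019).

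\bibitem{LuS} W. Luo and P. Sarnak, \emph{Number variance for arithmetic hyperbolic surfaces}, Comm. Math. Phys. 161 (1994).

\bibitem{MR} C. Maclachlan and A. W. Reid, \emph{The arithmetic of hyperbolic 3-manifolds}, Springer, 2003.

\bibitem{Ma} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{Ot} J.-P. Otal, \emph{Le spectre marqu\'e des longueurs des surfaces \`a courbure n\'egative}, Ann. of Math. 131 (1990).

\bibitem{PS} M. Pollicott and R. Sharp, \emph{Exponential error terms for growth functions on negatively curved surfaces}, Amer. J. Math. 120 (1998).

\bibitem{PR} G. Prasad and A. S. Rapinchuk, \emph{Existence of irreducible $\R$-regular elements in Zariski-dense subgroups}, Math. Res. Lett. 10 (2003).

\bibitem{Ra} M. Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. 63 (1991).

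\bibitem{Re} A. W. Reid, \emph{Isospectrality and commensurability of arithmetic hyperbolic 2- and 3-manifolds}, Duke Math. J. 65 (1992).

\bibitem{Sa} P. Sarnak, \emph{Arithmetic quantum chaos}, The Schur lectures (1992), Israel Math. Conf. Proc. 8, 1995.

\bibitem{Sch} E. Schenck, \emph{Exponential gaps in the length spectrum}, arXiv:1806.06764.

\bibitem{Sm} P. Schmutz, \emph{Arithmetic groups and the length spectrum of Riemann surfaces}, Duke Math. J. 84 (1996).

\bibitem{Sh} L. P. Shilnikov, \emph{On a Poincar\'e--Birkhoff problem}, Math. USSR Sb. 3 (1967).

\bibitem{SR} M. Sieber and K. Richter, \emph{Correlations between periodic orbits and their r\^ole in spectral statistics}, Phys. Scripta T90 (2001).

\bibitem{Si} K. Sigmund, \emph{On the space of invariant measures for hyperbolic flows}, Amer. J. Math. 94 (1972).

\bibitem{Ta} K. Takeuchi, \emph{A characterization of arithmetic Fuchsian groups}, J. Math. Soc. Japan 27 (1975).

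\end{thebibliography}

\end{document}
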